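\documentclass[a4paper,11pt]{article}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{assumption}{Assumption}

\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cT}{\mathcal{T}}

\begin{document}

\title{Stability of Random Euclidean Semi-Matchings, and a Quantitative Central Limit Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a central limit theorem for the length of the minimal semi-matching of $n$ uniform points in $[0,1]^d$, in every dimension $d\geq 2$. The convergence holds at a polynomial rate in Kolmogorov distance, and the variance is asymptotic to a positive multiple of $n^{1-2/d}$. Up to a factor $2$, this length is the value of the assignment relaxation of the Euclidean travelling salesman problem. The proof combines linear programming duality, the Efron--Stein inequality and Stein's method.

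The main step is a power-law stability estimate: a semi-matching whose length is within a factor $1+\varepsilon$ of the minimum differs from the optimal one on a fraction $O(\varepsilon^{a})+o(1)$ of its edges, where $a=a(d)>0$.
\end{abstract}

\section{Introduction}

The probabilistic study of Euclidean optimization problems began with the theorem of Beardwood, Halton and Hammersley \cite{BHH59} on the shortest tour through random points. Subadditivity has since given laws of large numbers for a wide class of such problems, as described in the monographs \cite{Ste97,Yuk98}. It says very little about fluctuations. Proving that the optimal values are asymptotically Gaussian is a long-standing problem of the subject; see \cite{Ste97,Yuk98,Cha14}.

This paper solves that problem for the minimal semi-matching, introduced by Steele \cite{Ste92}. Let $Y\subset\R^d$ be a finite set with at least two points. A \emph{semi-matching} of $Y$ assigns a weight $m_e\geq0$ to each pair $e=\{x,y\}$ of distinct points, so that $\sum_{y\neq x}m_{xy}=1$ for every $x$. Writing $|e|=|x-y|$, we set
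\begin{equation}\label{eq_primal}
\ell(m):=\sum_e m_e|e|,\qquad L(Y):=\min_m \ell(m),
\end{equation}
and $L(Y):=0$ if $Y$ has fewer than two points.

The same quantity is known in two other forms. If $\pi$ ranges over the derangements of $Y$, that is, the permutations without fixed points, then
\begin{equation}\label{eq_assign}
2L(Y)=\min_\pi\sum_{x\in Y}|x-\pi(x)|.
\end{equation}
This is the assignment relaxation of the travelling salesman problem, in which one drops the requirement that $\pi$ be a single cycle. By duality, $L(Y)$ is also the largest sum of radii of non-overlapping balls centered at the points of $Y$; see \cite{Epp17}.

For $n$ independent uniform points in $[0,1]^d$, Steele \cite{Ste92} proved that $n^{-(d-1)/d}L$ converges to a constant, and gave deviation inequalities. To our knowledge, neither a limit law nor the existence of a limiting variance has been established for $L$ in any dimension $d\geq2$. The usual route to a central limit theorem in geometric probability is stabilization \cite{PY01}, which asks that the cost of adding a point be determined by its surroundings. For the minimal spanning tree this can be checked through percolation \cite{KL96,Ale96}. For $L$, a new point may change the optimum along an alternating path, and there is no a priori control on how far this path goes.

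We obtain results of two kinds. The first concern the optimal solution. We show that nearly optimal semi-matchings are close to it, with a power-law bound (Theorem \ref{thm_stab} and Corollary \ref{cor_stab}). It follows that the optimum is determined near a typical point by the sample around that point, up to a polynomially small probability (Theorem \ref{thm_local}). The second concern the optimal value. We show that its normalized variance has a positive limit (Theorem \ref{thm_var}), and that it satisfies a central limit theorem with a polynomial rate (Theorem \ref{thm_clt}).

The stability estimate comes from double counting. A long alternating path of small cost allows many dual variables to move together. This motion can be blocked by inserting a small triangle of new points almost anywhere along the path. On the other hand, no configuration contains more than two triangles whose removal would release a given motion. Long cheap paths must therefore be rare. The argument needs odd cycles to be admissible, and we make no claim about perfect matchings, $2$-factors or tours. The exponents it gives are small, and we do not expect them to be sharp.

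\section{On stability of the optimal semi-matching}

It is convenient to scale the sample so that its density is of order one.

\begin{assumption}
We have $d\geq2$ and $n\geq4$, and $X=\{X_1,\dots,X_n\}$ consists of independent uniform points in a cube $Q\subset\R^d$ of volume $V\in[n/2,2n]$.
\end{assumption}

The letters $c,C$ denote positive constants that depend only on $d$. If $Q'\subset Q$ is a cube, $x\in Q'$ and $t\leq\diam Q'$, then $B(x,t)\cap Q'$ has volume at least $ct^d$. Hence
\begin{equation}\label{eq_tail}
\Prob\big(B(x,t)\cap Q'\text{ contains fewer than two of }X_3,\dots,X_n\big)\leq Ce^{-ct^d}.
\end{equation}

\begin{defn}
A semi-matching is \emph{half-integral} if it has the form
$$m^\pi_{xy}=\tfrac12\big(\mathbf 1_{\pi(x)=y}+\mathbf 1_{\pi(y)=x}\big)$$
for a derangement $\pi$. The \emph{pattern} of $m$ at $x$ is the vector $(m_{xy})_{y\neq x}$. We write $\|m\|_1=\sum_e|m_e|$.
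\end{defn}

A semi-matching is a symmetric doubly stochastic matrix with zero diagonal. By Birkhoff's theorem it is a convex combination of half-integral ones, which proves \eqref{eq_assign}.

\begin{defn}
A \emph{packing} of $Y$ is a vector $r\in[0,\infty)^Y$ whose \emph{slacks} $s_{xy}:=|x-y|-r_x-r_y$, $x\neq y$, are all nonnegative. It is \emph{optimal} if it maximizes $\sum_x r_x$.
\end{defn}

In any packing, $r_x$ is at most the distance from $x$ to its nearest neighbor. The following deterministic facts will be used repeatedly.

\begin{lem}\label{lem_basic}
Let $Y$ have at least two points.

(i) If $r$ is an optimal packing, then $\sum_xr_x=L(Y)$, and every semi-matching $m'$ satisfies
\begin{equation}\label{eq_excess}
\ell(m')-L(Y)=\sum_e m'_es_e.
\end{equation}

(ii) Let $r_x^+$ and $r_x^-$ be the largest and smallest values of $r_x$ among optimal packings. Then $\frac12(r^++r^-)$ is an optimal packing.

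(iii) Let $x\notin Y$, and let $d_1\leq d_2$ be the distances from $x$ to its two nearest points in $Y$. Then $-d_2\leq L(Y\cup\{x\})-L(Y)\leq d_1$.
\end{lem}

\begin{proof}
(i) The dual of \eqref{eq_primal} is to maximize $\sum_x r_x$ over $r\in\R^Y$ with nonnegative slacks. Suppose a maximizer has $r_x<0$. There is $y$ with $s_{xy}=0$, and for every other point $z$,
$$r_z\leq|z-y|-r_y=|z-y|-|x-y|+r_x\leq|z-x|.$$
We may therefore replace $(r_x,r_y)$ by $(0,|x-y|)$, which preserves the sum and the constraints. Repeating this gives a nonnegative maximizer. Identity \eqref{eq_excess} follows from $\sum_{e=\{x,y\}}m'_e(r_x+r_y)=\sum_xr_x$.

(ii) Choosing an optimal packing with $r_x=r_x^+$ shows that $r_x^++r_y^-\leq|x-y|$. If $\{x,y\}$ is in the support of an optimal semi-matching, then $r_x+r_y=|x-y|$ for all optimal packings, so this inequality is an equality. Thus $\frac12(r^++r^-)$ is a packing with zero slack on that support, and it is optimal.

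(iii) Restricting an optimal packing of $Y\cup\{x\}$ to $Y$ gives the upper bound. For the lower bound, take an optimal derangement of $Y\cup\{x\}$. If the cycle of $x$ has length at least three, we skip $x$. Otherwise $x$ is exchanged with some $y$. We then delete this cycle and insert $y$ after a point $z\in Y\setminus\{y\}$ with $|x-z|\leq d_2$. The sum in \eqref{eq_assign} grows by at most $2|y-z|-2|x-y|\leq2d_2$.
\end{proof}

We also need to know that sums of distances are rarely close to a prescribed value.

\begin{lem}\label{lem_sublevel}
Let $\kappa,\delta\in(0,1]$, $K\geq1$, $t\in\R$ and $1\leq k\leq4$. Let $p_1,\dots,p_k\in\R^d$ have mutual distances at least $\kappa$, and let $\frac12\leq|\beta_i|\leq1$. Then the set
$$E=\Big\{x:\ \max_i|x-p_i|\leq4K,\ \ \Big|\sum_i\beta_i|x-p_i|-t\Big|\leq\delta\Big\}$$
has volume at most $CK^{d+1}\kappa^{-1}\delta^{1/16}$.
\end{lem}

\begin{proof}
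We may assume that $E$ is nonempty, so that $|t|\leq17K$. For $\epsilon\in\{-1,1\}^k$ put $f_\epsilon(x)=\sum_i\epsilon_i\beta_i|x-p_i|-t$. The product $P=\prod_\epsilon f_\epsilon$ is even in each $|x-p_i|$, so it is a polynomial in $x$ of degree at most $q=2^k$. On $E$ we have $|P|\leq\delta(33K)^{q-1}$.

Let $e_1,e_2$ be orthonormal, and consider the segment $p_1+\frac{\kappa}{100}e_1+ue_2$ with $0\leq u\leq\kappa/100$. Along it, the second derivative of $|x-p_1|$ is at least $35/\kappa$, while those of the other distances lie in $[0,2/\kappa]$. Hence $|f_\epsilon''|\geq1/\kappa$, and the set of $u$ with $|f_\epsilon|\leq\eta\kappa$ has length at most $C\sqrt\eta\,\kappa$. Taking for $\eta$ a small constant, we find a point of $B=B(p_1,4K)$ at which $|P|\geq(c\kappa)^q$.

The Remez inequality of Brudnyi and Ganzburg \cite{BG73} states that
$$\sup_B|P|\leq\big(4d\,|B|/|E|\big)^q\sup_E|P|$$
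for a polynomial of degree at most $q$ and a subset $E$ of positive volume of a convex body $B$. Since $q\leq16$, the lemma follows.
\end{proof}

Two distinct half-integral semi-matchings have different patterns at some point. Conditioning on the other points and letting $\delta\to0$ in Lemma \ref{lem_sublevel}, we see that their lengths are almost surely different. So $X$ almost surely has a unique optimal semi-matching. It is half-integral, and we denote it by $m$.

\subsection{Small excess length forces closeness to the optimum}

Set $A:=d+1+48(2d+1)(3d+1)$ and $a:=1/(A+1)$. The rest of the paper is built on the following estimate.

\begin{thm}\label{thm_stab}
For $1\leq K\leq n^{1/(2d)}$ there is a random variable $Z\geq0$ with $\E Z\leq Cn/K$ such that, almost surely, every semi-matching $m'$ of $X$ satisfies
\begin{equation}\label{eq_stab}
\|m'-m\|_1\leq Z+CK^{A}\big(\ell(m')-L(X)\big).
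\end{equation}
\end{thm}

Lemma \ref{lem_basic}(i) and \eqref{eq_tail} give $\E L(X)\leq Cn$. The choice $K=\min(\varepsilon^{-a},n^{1/(2d)})$ therefore yields a scale-free statement.

\begin{cor}\label{cor_stab}
For $0<\varepsilon\leq1$,
$$\E\max\Big\{\tfrac1n\|m'-m\|_1:\ \ell(m')\leq(1+\varepsilon)L(X)\Big\}\leq C\big(\varepsilon^{a}+n^{-1/(2d)}\big).$$
\end{cor}

\noindent We compare this with earlier work before turning to the proof.
\begin{itemize}
\item Letting $n\to\infty$ and then $\varepsilon\to0$ gives \emph{asymptotic essential uniqueness}. Aldous \cite{Ald01} introduced this property and proved it for the assignment problem with independent costs.
\item Aldous and Percus \cite{AP03} proposed that changing a fraction $\delta$ of an optimal solution costs a power of $\delta$, and predicted the exponent $3$ for matchings and tours. The exponent $2$ was proved for minimal spanning trees in \cite{ABL08}. Corollary \ref{cor_stab} gives a power-law lower bound on this cost for semi-matchings. It does not identify the exponent.
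\item For the monomer-dimer model on $\mathbb Z^d$ with independent weights, Krishnan and Ray \cite{KR24} excluded infinite alternating paths by studying how far one weight can move before the ground state changes. We use this kind of perturbation too, but in finite volume and with dependent edge lengths.
\end{itemize}

Since $\|m'-m\|_1\leq n$, it is enough to prove Theorem \ref{thm_stab} when $K$ exceeds a large constant depending on $d$. We fix such a $K$ until the end of this section, and put
$$\kappa=K^{-(2d+1)},\qquad\delta=K^{-48(2d+1)},\qquad h=\delta/20,\qquad N=\lceil K^{d+1}h^{-3d}\rceil .$$
In the rest of this section, $r$ is the optimal packing of $X$ given by Lemma \ref{lem_basic}(ii), and $s$ denotes its slacks.

\subsection{Most points leave room for a small triangle}

\begin{defn}
A point $x\in X$ is \emph{regular} if the following conditions hold.
\begin{itemize}
\item[(R1)] Every $y\in X$ has another point of $X$ within distance $\max(K,|x-y|/4)$.
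\item[(R2)] The ball $B(x,4K)$ lies in $Q$ and contains at most $K^{d+1}$ points of $X$.
\item[(R3)] The points of $X\cap B(x,4K)$ have mutual distances at least $\kappa$, and any two of them other than $x$ form an angle at most $\pi-\kappa$ at $x$.
\item[(R4)] Every half-integral semi-matching whose pattern at $x$ differs from that of $m$ has length at least $L(X)+\delta$.
\end{itemize}
\end{defn}

If $x$ satisfies (R1), then every packing $r'$ of $X$ obeys
\begin{equation}\label{eq_far}
r'_x\leq K,\qquad |x-y|-r'_x-r'_y\geq2K\quad\text{whenever }|x-y|\geq4K.
\end{equation}
The bound for (R4) in the next lemma is a geometric version of the isolation lemma \cite{MVV87,BV06}.

\begin{lem}\label{lem_regular}
The number $I$ of points that are not regular satisfies $\E I\leq Cn/K$.
\end{lem}

\begin{proof}
Take $x=X_1$. By \eqref{eq_tail} and a union bound over $y$, condition (R1) fails with probability at most $CK^de^{-cK^d}$. By Markov's inequality, (R2) fails with probability at most $CKn^{-1/d}+C/K$. Counting pairs shows that (R3) fails with probability at most $CK^d\kappa^d+CK^{2d}\kappa^{d-1}$. Each of these bounds is at most $C/K$.

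For a feasible half-integral pattern $p$ at $x$, the least length of a half-integral semi-matching with this pattern is
$$F_p(x)=c_p+\sum_yp_y|x-y|,$$
where $c_p$ depends only on $X_2,\dots,X_n$. Suppose that (R1) and (R3) hold and (R4) fails. Then $|F_p(x)-F_{p'}(x)|\leq\delta$ for two distinct patterns $p,p'$ with $F_p(x),F_{p'}(x)<L(X)+\delta$. By \eqref{eq_excess} and \eqref{eq_far}, both are supported in $B(x,4K)$.

Now condition on $X_2,\dots,X_n$. For a given pair of patterns, Lemma \ref{lem_sublevel} bounds the probability of this event by $CK^{d+1}\kappa^{-1}\delta^{1/16}/V$. A relevant pair involves at most four points, which form a set of diameter at most $8K$. The expected number of such pairs is at most $CnK^{3d}$. The total probability is thus at most $CK^{6d+2}\delta^{1/16}=C/K$.
\end{proof}

We call three points a \emph{triangle} of a semi-matching if the three pairs they form have weight $\frac12$. For three distinct points $z_1,z_2,z_3$, the equations $t_i+t_j=|z_i-z_j|$ have the unique solution
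\begin{equation}\label{eq_tri}
t_i=\tfrac12\big(|z_i-z_j|+|z_i-z_k|-|z_j-z_k|\big)\geq0,\qquad\{i,j,k\}=\{1,2,3\}.
\end{equation}

\begin{lem}\label{lem_room}
There are pairwise disjoint sets $\cT_x\subset Q^3$, indexed by the regular points and of volume at least $ch^{3d}$, with the following property. If $(z_1,z_2,z_3)\in\cT_x$, then $|z_1-x|\leq r_x+4h$, and $m$ together with the triangle $T=\{z_1,z_2,z_3\}$ is an optimal semi-matching of $X\cup T$.
\end{lem}

\begin{proof}
Let $x$ be regular. We first show that $r_x\geq\kappa^3/20$. Take an optimal packing $r'$ with $r'_x=r_x^+$. At least one pair $\{x,y\}$ has zero slack for $r'$, and all such $y$ lie in $B(x,4K)$ by \eqref{eq_far}. If there is only one, then $r'_y=0$, since otherwise some radius could be moved from $y$ to $x$. In that case $r'_x=|x-y|\geq\kappa$. If there are two, say $y$ and $z$, then (R3) and the law of cosines give
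$$2r'_x\geq|x-y|+|x-z|-|y-z|\geq\tfrac12\kappa(1-\cos\kappa)\geq\kappa^3/5 .$$
In both cases $r_x\geq r_x^+/2\geq\kappa^3/20$.

Let $A_x$ be the set of $z\in\R^d$ such that
$$r_x+3h\leq|z-x|\leq r_x+4h,\qquad |z-y|\geq r_y+5h\quad\text{for all }y\in X\setminus\{x\}.$$
These sets are pairwise disjoint. To estimate their volume, write $z=x+v\omega$ with $|\omega|=1$ and $v\in[r_x+3h,r_x+4h]$. For $y\notin B(x,4K)$ the second condition follows from \eqref{eq_far}. For any other $y\neq x$, let $D=|x-y|$ and let $\theta$ be the angle between $\omega$ and $y-x$. If $1-\cos\theta\geq9h/v$, then, using $v\geq5h$,
$$|z-y|^2=(D-v)^2+2vD(1-\cos\theta)\geq(D-v+9h)^2 .$$
Since $r_y\leq D-v+4h$, this gives $|z-y|\geq r_y+5h$. Each $y$ therefore excludes a fraction at most $C(h/\kappa^3)^{1/2}$ of the directions. By (R2) at least half of the directions remain, and $|A_x|\geq ch^d$.

Let $\cT_x$ consist of the triples of distinct points with $z_1\in A_x$ and $z_2,z_3\in B(z_1,h)$. They lie in $Q$ by (R2) and \eqref{eq_far}. The radii \eqref{eq_tri} are at most $h$, and $|z_i-y|\geq r_y+2h$ for all $y\in X$. So these radii extend $r$ to a packing of $X\cup T$. Its slack vanishes on the support of $m$ and on the sides of $T$, which proves optimality.
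\end{proof}

\subsection{At most two triangles are pivotal}

Let $Y$ be a finite set with a unique optimal semi-matching $m^Y$, and let $e=\{x,y\}\subset Y$. We shorten $e$ by $\delta$ and consider the dual solutions that still certify $m^Y$. Namely, $\cD_e(Y)$ is the set of $\rho\in\R^Y$ such that
$$\rho_z+\rho_w\leq|z-w|-\delta\,\mathbf 1_{\{z,w\}=e}\quad\text{for all }z\neq w,\qquad\text{with equality if }m^Y_{zw}>0.$$
By complementary slackness, $\cD_e(Y)$ is nonempty exactly when $m^Y$ remains optimal for the modified lengths. Put
$$\varphi_{xy}(Y):=\inf\{\rho_x:\rho\in\cD_e(Y)\},\qquad\inf\emptyset=+\infty .$$

\begin{defn}
A set $T\subset Y\setminus\{x,y\}$ is \emph{pivotal} for the ordered pair $(x,y)$ in $Y$ if it is a triangle of $m^Y$ and $\varphi_{xy}(Y\setminus T)<\varphi_{xy}(Y)$.
\end{defn}

The definition makes sense because the restriction of $m^Y$ is the unique optimal semi-matching of $Y\setminus T$. The next proof uses closure under the median, a standard tool for constraints in two variables; see \cite{JCC98}.

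\begin{lem}\label{lem_pivotal}
At most two triangles are pivotal for $(x,y)$ in $Y$.
\end{lem}

\begin{proof}
Suppose that $T_1,T_2,T_3$ are distinct and pivotal. They are disjoint. Choose $\rho^i\in\cD_e(Y\setminus T_i)$ with $\rho^i_x<\varphi_{xy}(Y)$, and extend $\rho^i$ to $T_i$ by \eqref{eq_tri}. The equality constraints force $\rho^i$ to be given by \eqref{eq_tri} on the other two triangles as well. So the three vectors agree on $U=T_1\cup T_2\cup T_3$.

Let $\rho$ be their coordinatewise median. We check the constraint of $\cD_e(Y)$ for each pair $\{z,w\}$.
\begin{itemize}
\item If $z,w\notin U$, all three vectors satisfy it. The median is monotone and commutes with $t\mapsto\mathrm{const}-t$, so $\rho$ satisfies it too, with equality when required.
\item If $z\in T_i$ and $w\notin U$, the constraint is an upper bound on the coordinate $w$ alone. Two of the three vectors satisfy this bound, and hence so does $\rho$.
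\item If $z,w\in U$, choose $k$ with $z,w\notin T_k$. Then $\rho$ agrees with $\rho^k$ at both points.
\end{itemize}
Thus $\rho\in\cD_e(Y)$ and $\rho_x<\varphi_{xy}(Y)$, which is absurd.
\end{proof}

For distinct $x,y\in X$, let $W_{xy}$ be the volume of the set of $(z_1,z_2,z_3)\in Q^3$ such that $T=\{z_1,z_2,z_3\}$ is pivotal for $(x,y)$ in $X\cup T$. Let $W$ be the sum of $W_{xy}$ over ordered pairs with $|x-y|\leq4K$.

Add three more independent uniform points to $X$. The enlarged sample almost surely has a unique optimum. Given $X_1$ and $X_2$, its other $n+1$ points are exchangeable. By Lemma \ref{lem_pivotal}, the last three are then pivotal for $(X_1,X_2)$ with conditional probability at most $2/\binom{n+1}{3}$. Consequently
\begin{equation}\label{eq_W}
\E W\leq n^2\,\Prob(|X_1-X_2|\leq4K)\,\frac{2V^3}{\binom{n+1}{3}}\leq CK^dn .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm_stab}]
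The left side of \eqref{eq_stab} is convex in $m'$ and the right side is affine. We may therefore assume that $m'=m^{\pi'}$, and we write $m=m^\pi$. Let
$$S=\big\{x\in X:\ \pi'(x)\neq\pi(x)\ \text{ and }\ m'_{x\pi'(x)}>m_{x\pi'(x)}\big\}.$$
Since $m$ and $m'$ have the same total weight, $\|m'-m\|_1=2\sum_e(m'_e-m_e)_+\leq|S|$.

Let $\tau=\pi^{-1}\circ\pi'$. For $x\in X$ and $k\in\mathbb Z$, define
$$x_k=\tau^k(x),\qquad y_k=\pi'(x_k)=\pi(x_{k+1}),\qquad s_k=s_{x_ky_k}.$$
Call $x\in S$ \emph{good} if it is regular, if $\sum_{|k|\leq N}s_k\leq\delta/8$, and if at least half of the entries in each of the lists $(x_1,\dots,x_N)$ and $(y_{-1},\dots,y_{-N})$ are regular. For each $k$, the maps $x\mapsto x_k$ and $x\mapsto y_k$ are bijections of $X$. Moreover $\sum_xs_{x\pi'(x)}=2(\ell(m')-L(X))$ by \eqref{eq_excess}. Markov's inequality shows that the number of points of $S$ that are not good is at most
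\begin{equation}\label{eq_notgood}
5I+48N\delta^{-1}\big(\ell(m')-L(X)\big).
\end{equation}

Fix a good point $x=x_0$, and let $e=\{x_0,y_0\}$. We claim that
\begin{equation}\label{eq_claim}
|x_0-y_0|\leq4K\qquad\text{and}\qquad W_{x_0y_0}+W_{y_0x_0}\geq cNh^{3d}.
\end{equation}
The first assertion follows from \eqref{eq_far} and $s_0\leq\delta/8$.

For the second, we first note that none of the pairs $\{x_{k+1},y_k\}$ equals $e$. Indeed, $\pi(x_0)\neq y_0$, so equality would require $x_{k+1}=y_0$ and $\pi(y_0)=x_0$. Then $m_e=\frac12$, and $m'_e>m_e$ forces $\pi'(y_0)=x_0$. So $y_0$ would be a fixed point of $\tau$ in the orbit of $x_0$, which is impossible.

By (R4), $m$ remains optimal when $e$ is shortened by $\delta$, so $\cD_e(X)$ is nonempty. Take any $\rho\in\cD_e(X)$ and set $u=\rho-r$. The pairs $\{x_{k+1},y_k\}$ lie in the support of $m$ and differ from $e$, so $u(y_k)=-u(x_{k+1})$. The constraints for the pairs $\{x_k,y_k\}$ then give
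\begin{equation}\label{eq_chain}
u(x_k)-u(x_{k+1})\leq s_k\quad(k\in\mathbb Z),\qquad u(x_0)+u(y_0)=u(x_0)-u(x_1)\leq s_0-\delta .
\end{equation}
If the orbit of $x_0$ had at most $N$ points, summing around it would give $0\leq\delta/8-\delta$. Hence each of our two lists has $N$ distinct entries. Summing the first inequality in \eqref{eq_chain} also shows that, for $1\leq k\leq N$,
\begin{equation}\label{eq_prop}
u(x_0)\geq-u(y_{-k})-\delta/8,\qquad u(y_0)\geq-u(x_k)-\delta/8 .
\end{equation}
These two bounds hold for every $\rho\in\cD_e(X)$. The second inequality in \eqref{eq_chain} implies that
$$\varphi_{x_0y_0}(X)\leq r_{x_0}-3\delta/8\qquad\text{or}\qquad\varphi_{y_0x_0}(X)\leq r_{y_0}-3\delta/8 .$$

Assume the first alternative. Let $w$ be a regular point among $y_{-1},\dots,y_{-N}$. For almost every triple $T$ in $\cT_w$, the optimum of $X\cup T$ is unique, and by Lemma \ref{lem_room} it consists of $m$ and the triangle $T$. Every $\rho\in\cD_e(X\cup T)$ then restricts to an element of $\cD_e(X)$. It also satisfies $\rho_{z_1}\geq0$ by \eqref{eq_tri}, and so $\rho_w\leq|w-z_1|\leq r_w+4h$. From \eqref{eq_prop} we obtain
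$$\varphi_{x_0y_0}(X\cup T)\geq r_{x_0}-4h-\delta/8>r_{x_0}-3\delta/8\geq\varphi_{x_0y_0}(X).$$
Thus $T$ is pivotal for $(x_0,y_0)$. There are at least $N/2$ choices of $w$, and the sets $\cT_w$ are disjoint, so $W_{x_0y_0}\geq cNh^{3d}$. Under the second alternative, the same argument with $w$ among $x_1,\dots,x_N$ gives $W_{y_0x_0}\geq cNh^{3d}$. This proves \eqref{eq_claim}.

Each ordered pair appears in \eqref{eq_claim} for at most two good points. Since $Nh^{3d}\geq K^{d+1}$, there are at most $CK^{-d-1}W$ good points. Put $Z=5I+CK^{-d-1}W$, which does not depend on $m'$. Lemma \ref{lem_regular} and \eqref{eq_W} give $\E Z\leq Cn/K$. Finally $N/\delta\leq CK^A$, and \eqref{eq_stab} follows from \eqref{eq_notgood}.
\end{proof}

\section{Locality bounds}

Divide $Q$ into congruent cubes $Q_i$ of side $R\geq1$, which we call blocks, and set
$$G(X):=\sum_iL(X\cap Q_i).$$
Let $m^R$ be the union of the optimal semi-matchings of the sets $X\cap Q_i$. A point that is alone in its block has pattern zero in $m^R$. In this section we compare $m$ with $m^R$, and then $L$ with $G$.

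\subsection{The optimum is locally determined}

\begin{thm}\label{thm_local}
The patterns of $m$ and $m^R$ at $X_1$ differ with probability at most $CR^{-a}$.
\end{thm}

\begin{proof}
Take an optimal packing $r'$ in each block, giving radius zero to points that are alone. Replace $r'_x$ by zero whenever it exceeds the distance from $x$ to the boundary of its block. The result is a packing of $X$, so
$$G(X)-L(X)\leq\sum_i\sum_{x\in X\cap Q_i}r'_x\,\mathbf 1_{r'_x>\dist(x,\partial Q_i)} .$$
By \eqref{eq_tail}, a point at distance $t$ from the boundary of its block contributes at most $Ce^{-ct}$ in conditional expectation. The density of this distance is at most $2d/R$. Hence $\E[G(X)-L(X)]\leq Cn/R$.

We next complete $m^R$ to a semi-matching $m'$ of $X$. Let $J\leq V/R^d$ be the number of points that are alone in their blocks. If $J\geq2$, we add an optimal semi-matching of these points. The radii in any packing of them have $d$-th powers summing to at most $CV$. By H\"older's inequality and Lemma \ref{lem_basic}(i), the added length is at most $CV^{1/d}J^{1-1/d}$. If $J=1$, we insert the point into an existing cycle, at a cost at most $\diam Q$. In all cases
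$$\ell(m')\leq G(X)+Cn/R,\qquad\|m'-m^R\|_1\leq Cn/R .$$

Theorem \ref{thm_stab} applies with $K=R^a$, because $R\leq(2n)^{1/d}$ and $a\leq1/4$. It gives $\E\|m-m^R\|_1\leq CnR^{-a}$. The number of points at which the patterns differ is at most $4\|m-m^R\|_1$, and we conclude by exchangeability.
\end{proof}

\subsection{Locality of the optimum controls the variance}

Theorem \ref{thm_local} says that $L$ and $G$ usually have the same gradient with respect to the position of a point. To bound the variance of $L-G$, we need the same conclusion for the cost of adding a point. We pass from one to the other by first moving two old points close to the new one, where it can be added almost for free.

\begin{thm}\label{thm_approx}
Let $n\geq5$ and $V=n$, and put $H=L-G$. There is $b=b(d)>0$ such that
$$\E\big(H(X)-H(X\setminus\{X_n\})\big)^2\leq CR^{-2b}\qquad\text{and}\qquad\Var H(X)\leq CnR^{-2b}.$$
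\end{thm}

\begin{proof}
Write $x=X_n$, $Y=X\setminus\{X_n\}$ and $\Delta(x,Y)=H(Y\cup\{x\})-H(Y)$. By Lemma \ref{lem_basic}(iii), adding $x$ changes $L$ by at most the distance to its second nearest point in $Y$. It changes $G$ by at most the corresponding distance inside its block, or by at most the diameter of the block if the block has fewer than two points of $Y$. Thus \eqref{eq_tail} gives $\E\Delta^4\leq C$.

Let $t=1+\log R$. Let $\Omega$ be the event that $B(x,t)$ lies in the interior of a block and contains at least two points of $Y$. Then $\Prob(\Omega^c)\leq Ct/R$. For $0<\lambda\leq1$, obtain $Y^\lambda$ from $Y$ by replacing each of the two points $y$ nearest to $x$ by $x+\lambda(y-x)$. On $\Omega$ these points stay in their block, and Lemma \ref{lem_basic}(iii) gives
\begin{equation}\label{eq_small}
|\Delta(x,Y^\lambda)|\leq2\lambda t .
\end{equation}
The moved points remain the two nearest to $x$. So, outside a null set, $(x,Y)\mapsto(x,Y^\lambda)$ is an injective map of $Q^n$ into itself with Jacobian $\lambda^{2d}$. For every measurable $F\geq0$ it follows that
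\begin{equation}\label{eq_ac}
\E F(x,Y^\lambda)\leq\lambda^{-2d}\,\E F(x,Y).
\end{equation}

At a configuration with a unique optimum, the gradient of $L$ with respect to a point $y$ is $\sum_zm_{yz}(y-z)/|y-z|$. The same formula holds almost everywhere for $G$, with $m^R$ in place of $m$. The gradient of $H$ with respect to $y$ thus has norm at most $2$, and vanishes if the two patterns at $y$ agree.

For a configuration $Y'$, let $\Gamma(x,Y')$ count the points of $Y'\setminus\{x\}$ in $B(x,t)$ at which the global and block optima of $Y'$ have different patterns. On $\Omega$, the function $\lambda\mapsto\Delta(x,Y^\lambda)$ is Lipschitz. By \eqref{eq_ac} and Fubini's theorem, almost surely on $\Omega$ and for almost every $\lambda$,
\begin{equation}\label{eq_deriv}
\Big|\frac{d}{d\lambda}\Delta(x,Y^\lambda)\Big|\leq2t\big(\Gamma(x,Y^\lambda)+\Gamma(x,Y^\lambda\cup\{x\})\big).
\end{equation}
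Since $x$ is independent of $Y$, Theorem \ref{thm_local} for $n-1$ points gives $\E\Gamma(x,Y)\leq Ct^dR^{-a}$. By exchangeability and the Cauchy--Schwarz inequality,
$$\E\Gamma(x,X)=\E\Big[\mathbf 1_{\{\text{patterns differ at }X_1\}}\sum_{j\geq2}\mathbf 1_{|X_j-X_1|\leq t}\Big]\leq Ct^dR^{-a/2}.$$

Integrate \eqref{eq_deriv} over $[\lambda_0,1]$, and use \eqref{eq_small} and \eqref{eq_ac}. This yields
$$\E|\Delta|\leq C(t/R)^{1/2}+2\lambda_0t+Ct^{d+1}\lambda_0^{-2d}R^{-a/2}.$$
With $\lambda_0=R^{-a/(8d)}$, the right side is at most $CR^{-c}$. The first claim now follows from $\E\Delta^2\leq(\E|\Delta|)^{2/3}(\E\Delta^4)^{1/3}$. The second follows from the Efron--Stein inequality \cite{ES81}, in the form $\Var H(X)\leq\sum_j\E\big(H(X)-H(X\setminus\{X_j\})\big)^2$.
\end{proof}

\section{Applications}

We return to the unit cube. Let $L_n$ be the value of $L$ on $n$ independent uniform points in $[0,1]^d$. In the proofs we take $V=n$, so that $L(X)$ has the law of $n^{1/d}L_n$.

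\subsection{Variance asymptotics}

\begin{thm}\label{thm_var}
For every $d\geq2$ there is $\sigma_d\in(0,\infty)$ such that
$$\lim_{n\to\infty}n^{2/d-1}\Var L_n=\sigma_d^2 .$$
\end{thm}

An upper bound of this order already follows from Lemma \ref{lem_basic}(iii) and the Efron--Stein inequality. For recent concentration estimates in related Euclidean problems, see \cite{DMT26}. What is new here is that the limit exists and is positive.

\begin{proof}
Let $\mu_j=\E L_j$ and $\nu_j=\E L_j^2$, which grow at most polynomially. Put
$$\alpha_n=\E\big[L(X)-L(X\setminus\{X_n\})\big]=n^{1/d}(\mu_n-\mu_{n-1}).$$
Fix $R\geq1$, and use $B_n=\lfloor n^{1/d}/R\rfloor^d$ blocks, whose side $R_n$ tends to $R$. Let $J_1,J_2$ be the numbers of points in two of them. The blocks are independent given their counts, so
$$\Var G(X)=R_n^2\Big(B_n\big(\E\nu_{J_1}-(\E\mu_{J_1})^2\big)+B_n(B_n-1)\Cov(\mu_{J_1},\mu_{J_2})\Big).$$
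The count $J_1$ converges, with all its moments, to a Poisson variable $J$ of mean $R^d$. The multinomial formula gives, uniformly for $i,j\leq\log n$,
$$\frac{\Prob(J_1=i,J_2=j)}{\Prob(J_1=i)\Prob(J_2=j)}=1-\frac{(i-R_n^d)(j-R_n^d)}{n}+O_R\Big(\frac{\log^4n}{n^2}\Big).$$
Larger counts have probability smaller than any power of $1/n$. Therefore $n\Cov(\mu_{J_1},\mu_{J_2})$ tends to $-\Cov(\mu_J,J)^2$, and $n^{-1}\Var G(X)$ has a finite limit. Likewise, $\E[G(X)-G(X\setminus\{X_n\})]$ tends to $R\,\E[\mu_{J+1}-\mu_J]$.

By Theorem \ref{thm_approx}, each of the sequences $(n^{-1}\Var L(X))^{1/2}$ and $\alpha_n$ is within $CR^{-b}$ of a convergent sequence. As $R$ is arbitrary, both converge. Call the limits $\sigma_d$ and $\alpha$. Summing the increments gives $\mu_n/n^{1-1/d}\to\alpha d/(d-1)$. Half the nearest-neighbor distances form a packing, so $\mu_n\geq cn^{1-1/d}$. Hence $\alpha>0$.

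To see that $\sigma_d>0$, divide $Q$ into congruent cubic cells of diameter between $\alpha/8$ and $\alpha/4$, which is possible for large $n$. Let $F_{ij}$ be the event that $X_i$ and $X_j$ share a cell. These events are pairwise independent and have a common probability $p\geq c/n$. Given $F_{n-1,n}$, the first $n-1$ points are still independent and uniform. Lemma \ref{lem_basic}(iii) therefore gives, for large $n$,
$$\E[L(X)\mid F_{n-1,n}]\leq\E L(X)-\alpha_n+\alpha/4\leq\E L(X)-\alpha/2 .$$
So $\Cov(L(X),\mathbf 1_{F_{ij}})\leq-p\alpha/2$ for all $i<j$. Bessel's inequality now yields $\Var L(X)\geq\binom n2p\alpha^2/4\geq cn$.
\end{proof}

\subsection{A central limit theorem with polynomial rate}

Let $\Phi$ be the standard Gaussian distribution function.

\begin{thm}\label{thm_clt}
For every $d\geq2$ there are $c,C>0$ such that, for all $n\geq2$,
$$\sup_{t\in\R}\left|\Prob\left(\frac{L_n-\E L_n}{\sqrt{\Var L_n}}\leq t\right)-\Phi(t)\right|\leq Cn^{-c}.$$
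In particular, $n^{1/d-1/2}(L_n-\E L_n)$ converges in law to a centered Gaussian variable of variance $\sigma_d^2>0$.
\end{thm}

By \eqref{eq_assign} and Lemma \ref{lem_basic}(i), the same bound holds for the assignment relaxation of the travelling salesman problem, and for the largest sum of radii of non-overlapping balls centered at the sample.

The closest Euclidean results we know of concern the minimal spanning tree. Its central limit theorem is due to Kesten and Lee \cite{KL96} and, in the plane, to Alexander \cite{Ale96}. Chatterjee and Sen \cite{CS17} obtained rates for Poisson samples, polynomial for $d=2$ and logarithmic for $d\geq3$. Those proofs rely on the description of the tree by a greedy algorithm, which is not available for $L$.

For matching problems with independent edge weights, central limit theorems are known on sparse random graphs \cite{Cao21,JLS26} and on $\mathbb Z^d$ \cite{KR24}. Mordant \cite{Mor26} recently proved one for the random assignment problem. These results do not cover Euclidean lengths, which cannot be resampled one edge at a time.

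\begin{proof}[Proof of Theorem \ref{thm_clt}]
We may assume that $n$ is large. Choose blocks with side $R$ between $n^{1/(4d+8)}$ and $2n^{1/(4d+8)}$. Let $\hat L$ and $\hat G$ be $L(X)$ and $G(X)$, centered and scaled to unit variance. Theorems \ref{thm_approx} and \ref{thm_var} give $\Var G(X)\geq cn$ and
$$\big(\E(\hat L-\hat G)^2\big)^{1/2}\leq2\left(\frac{\Var(L(X)-G(X))}{\Var L(X)}\right)^{1/2}\leq CR^{-b}.$$

We treat $\hat G$ by Stein's method, through Theorem 2.5 of Chatterjee \cite{Cha08}. The interaction rule in that theorem is here the one joining two points when they lie in the same block. For a sum of functions of the individual blocks, the theorem reads as follows. Suppose that resampling one point changes $G$ by at most $M$. Let $\xi$ be the number of points, out of $n+4$ independent uniform ones, that lie in the block of the first. Then the Wasserstein distance from the law of $\hat G$ to the standard Gaussian law $\gamma$ satisfies
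$$W_1(\hat G,\gamma)\leq\frac{C\sqrt n\,M^2(\E\xi^4)^{1/4}}{\Var G(X)}+\frac{nM^3}{2(\Var G(X))^{3/2}}.$$
Lemma \ref{lem_basic}(iii) allows us to take $M=2\sqrt d\,R$, and $\E\xi^4\leq CR^{4d}$. Hence
$$W_1(\hat L,\gamma)\leq CR^{-b}+CR^{d+2}n^{-1/2}\leq Cn^{-c}.$$
The Kolmogorov distance to $\gamma$ is at most $2\sqrt{W_1}$, and the theorem follows.
\end{proof}

\end{document}
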